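\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e_1}
\newcommand{\dv}{\operatorname{div}'}
\newcommand{\sd}{\mathsf d}
\newcommand{\sw}{\mathsf w}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\inl}{\mathrm{in}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\title{Validity of Prandtl's theory for the steady entrance flow\\ in a semi-infinite pipe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

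\begin{abstract}
We solve the steady Navier--Stokes equations at large Reynolds number in a semi-infinite circular pipe with a no-slip wall and a prescribed concave inflow. The inflow may be uniform outside a wall layer of any thickness $\delta\ge C\e$, where $\e$ is the viscosity. The solution follows the boundary-layer equations along the whole pipe, with a relative error that tends to zero uniformly as $\e/\delta\to0$. For thin inflow layers, a Blasius layer forms, grows until it fills the pipe, and relaxes exponentially to Hagen--Poiseuille flow. This yields the classical laws for the entrance length and for the excess pressure drop. The proof uses no higher-order expansion. It rests on a scale-invariant estimate for the slope of the exact streamlines.
\end{abstract}

\section{Introduction}

A viscous fluid enters the pipe $\mathcal C=(0,\infty)\times B$, where $B=\{x'\in\mathbb R^2:r=|x'|<2\}$, with mean speed one. The radius $2$ removes some numerical factors, and the Reynolds number is $4/\e$. We write $\bu=(u,\bu')$ for the axial and transverse velocities, and set
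\[
 y=1-\frac{r^2}4,\qquad a=1-y.
\]
The wall is $y=0$, the axis is $y=1$, and Hagen--Poiseuille flow is $\bu_P=2y\,\be$. The entrance problem is
\begin{equation}\label{NS}
\left\{\begin{aligned}
 &\bu\cdot\nabla\bu+\nabla p=\e\Delta\bu,\qquad\nabla\cdot\bu=0&&\text{in }\mathcal C,\\
 &\bu=0&&\text{at }y=0,\\
 &u=u_0(y),\qquad\p_x\bu'=0&&\text{at }x=0,\\
 &\bu\to\bu_P&&\text{as }x\to\infty.
\end{aligned}\right.
\end{equation}
The inlet conditions prescribe the normal velocity and the vorticity of the incoming stream. We look for axisymmetric solutions without swirl.

Prandtl's theory predicts that $u\approx U(\e x,y)$, where $U(t,y)$ solves
\begin{equation}\label{BL}
\left\{\begin{aligned}
 &UU_t+VU_y=G(t)+(aU_y)_y,\qquad U_t+V_y=0,\\
 &U|_{y=0}=V|_{y=0}=V|_{y=1}=0,\qquad U|_{t=0}=u_0.
\end{aligned}\right.
\end{equation}
The pressure gradient $-G$ is an unknown, determined by conservation of flux.

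For $0<\delta\le1$ and $M\ge1$, let $\mathcal A(\delta,M)$ be the set of $u_0\in C^\infty([0,1])$ such that
\begin{equation}\label{data}
\begin{aligned}
 &u_0(0)=0,\qquad\int_0^1u_0\,dy=1,\qquad u_0'\ge0,\qquad u_0''\le0,\\
 &|u_0^{(j)}(y)|\le M\delta^{-j}e^{-y/\delta}\quad(j=1,2,3),\qquad|u_0''(0)|\le M\delta^{-3/2}.
\end{aligned}
\end{equation}
Every smooth profile satisfying the first line lies in some $\mathcal A(1,M)$. For one fixed $M$ and every $\delta$, the class contains the normalized Blasius layer $c_\delta f'(y/\delta)$. Here $2f'''+ff''=0$, $f(0)=f'(0)=0$ and $f'(\infty)=1$. Section~\ref{sec:profiles} shows that \eqref{BL} has a unique global regular solution $U$ for each $u_0\in\mathcal A(\delta,M)$.

\begin{theorem}[Main result]\label{main}
For each $M$ there are constants $\nu_0,c,C>0$ and a function $\mu$, with $\mu(\nu)\to0$ as $\nu\to0$, such that the following holds. If $u_0\in\mathcal A(\delta,M)$ and $0<\e\le\nu_0\delta$, then \eqref{NS} has an axisymmetric solution $\bu\in C^2(\overline{\mathcal C})$ without swirl, and
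\begin{align}
 |\bu-U(\e x,y)\,\be|&\le\mu(\e/\delta)\,U(\e x,y)&&\text{in }\overline{\mathcal C},\label{M1}\\
 |\bu-\bu_P|&\le Cy\,e^{-c\e x}&&\text{for }\e x\ge1.\label{M2}
\end{align}
\end{theorem}

Since \eqref{M1} is a relative bound, it also determines the wall shear to leading order at every station. When the inflow is nearly uniform, the flow forgets the shape of the inlet layer.

\begin{corollary}[Entrance laws]\label{laws}
There is a solution $U^*$ of \eqref{BL} with initial value $1$ that has the following properties. Fix $M$, and let $\delta\to0$ and $\e/\delta\to0$ in Theorem~\ref{main}.
\begin{enumerate}
\item If $\e x/\delta^2\to\infty$, then $u(x,y)/U^*(\e x,y)\to1$ uniformly in $y$. If also $\e x\to0$, then $u(x,y)/f'(y/\sqrt{\e x})\to1$ uniformly in $y$.
\item For $1<q<2$ there is a unique $t_q$ with $U^*(t_q,1)=q$. Any station $x$ at which the speed on the axis equals $q$ satisfies $\e x\to t_q$.
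\item The cross-sectional mean $\bar p$ of the pressure satisfies
\[
 \lim_{x\to\infty}\bigl(\bar p(0)-\bar p(x)-2\e x\bigr)\longrightarrow\frac13+\int_0^\infty\bigl(U^*_y(t,0)-2\bigr)\,dt.
\]
\end{enumerate}
\end{corollary}

Guo, Li, Ma and Zhang \cite{GLMZ} treat a short pipe with $\delta=\sqrt\e$, and take their end data from an expansion of order at least eight. Theorem~\ref{main} covers the whole pipe with data that are given in advance. It also reaches the viscous scale $\delta\sim\e$, at which the Reynolds number of the layer stops being large. On the other hand, we assume concavity and exclude swirl. We prove no rate for $\mu$ and no uniqueness for \eqref{NS}.

\subsection{Notation}

A prime on $\nabla$, $\Delta$ or $\operatorname{div}$ refers to the Cartesian variables $x'$. A \emph{radial field} has the form $\zeta=\zeta^r(x,r)\,x'/r$. The local thickness of the layer is
\[
 h(t)=\Bigl(\frac{\delta^2+t}{1+t}\Bigr)^{1/2},\qquad\text{and we also use}\qquad\ell(t)=(\delta^2+t)^{1/2}.
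\]
The function $h$ is concave, $\delta\le h\le1$, and $0\le(h^2)'\le1$. The symbols $\|\cdot\|$ and $(\cdot,\cdot)$ denote the norm and inner product of $L^2(dy)$ on a cross-section, and $\|\cdot\|_2$ denotes the norm of $L^2(dt\,dy)$. Constants in $\lesssim$ depend only on $M$ and on fixed exponents. Constants $C_K$ may also depend on the number $K$ introduced in Section~\ref{sec:prelim}.

\subsection{Overview of the proof}

Section~\ref{sec:profiles} shows that \eqref{BL} preserves concavity. This keeps the pressure gradient favorable and leads to scale-invariant bounds for all $t$. Uniqueness follows from a relative entropy inequality.

For \eqref{NS}, the main unknown is the slope $\sigma$ of the streamlines, a multiple of $\bu'/u$. In variables adapted to the local thickness, the vorticity equation is exactly
\[
 \nabla'(u^2\dv\sigma)+\p_x(u^2\p_x\sigma+\bn)=\Delta\varpi,\qquad\p_t\varpi=\Delta(u\sigma),
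\]
where $\bn$ is quadratic in $\bu'$. Testing with $\p_t\sigma$ controls $\sqrt u\,\nabla^2\sigma$ with no loss in $\e$, at the price of cubic terms.

We assume that the resulting norm is at most $K$ and that $\bu$ is close to $U\be$. Section~\ref{sec:prelim} controls the core by maximum principles. Section~\ref{sec:reg} shows that $u\nabla\sigma$ then has $3/10$ of an axial derivative, which is enough to make the cubic terms compact. In Section~\ref{sec:quot} they are therefore bounded through the profile $U$, and the bound $K$ improves to $CK^{5/6}$. In Section~\ref{sec:proof}, uniqueness for \eqref{BL} improves the closeness assumption. A degree argument, along a deformation of $u_0$ into the Poiseuille profile, then produces the solution.

\subsection{Other works}

Approximate solutions of \eqref{BL} go back to Schiller \cite{Sch}, and Hornbeck \cite{Hor} solved the system numerically. Van Dyke \cite{VD} discussed the formal matching near the inlet of a channel, including inlets with prescribed vorticity. Horgan and Wheeler \cite{HW} proved spatial decay of entry flows under a restriction on the Reynolds number.

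Finding steady flows that tend to Poiseuille flow is Leray's problem. It was solved for small flux by Amick \cite{Am} and by Ladyzhenskaya and Solonnikov \cite{LS}. At large flux, Wang and Xie \cite{WX1,WX2} treat perturbations of Hagen--Poiseuille flow; see \cite{GGKRS,JST} for plane channels. Sha, Wang and Xie \cite{SWX} show that a bounded axisymmetric flow without reversal in a doubly infinite pipe is Hagen--Poiseuille flow. Their square-root identity is closely related to the case of Lemma~\ref{uniq} in which the reference solution is $2y$.

Steady Prandtl expansions were justified over a moving plate by Guo and Nguyen \cite{GN}, and at a fixed wall, for short lengths or periods, by Guo and Iyer \cite{GI} and by G\'erard-Varet and Maekawa \cite{GVM}. Gao and Zhang \cite{GZ} allow any fixed length for concave layers. Iyer and Masmoudi \cite{IM} work on a whole quadrant near the Blasius solution, and Gao and Xin \cite{GX} in a convergent channel. In these works and in \cite{GLMZ}, the layer stays thin and the outer flow is given. To our knowledge, the passage from a thin layer to fully developed flow had not been justified.

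Several tools below are borrowed. Estimates for the quotient by a background velocity come from \cite{GN,GI}, and the favorable sign produced by concavity appears in \cite{GZ,IM}. We divide by the unknown velocity instead. The inviscid part of the resulting equation resembles the equation for the flow angle used by Hamel and Nadirashvili \cite{HN}. We take the form of the end conditions and the five-dimensional lift from \cite{GLMZ}. The regularization in von Mises variables follows Oleinik \cite{OS}, and our bound on the second derivative of $U$ is in the spirit of Aronson and B\'enilan \cite{AB}. For the classical Prandtl equation, downstream convergence to Blasius is due to Serrin \cite{Se}.

\section{Construction of the profiles}\label{sec:profiles}

\subsection{Global existence}

Put
\[
 \Omega=U_y,\quad g=-U_{yy},\quad F=-(aU_y)_y=ag+\Omega,\quad S=V/U,\quad k=-S_y,\quad\cD=\p_t+S\p_y.
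\]
The equations in \eqref{BL} become
\begin{equation}\label{BL2}
 U_t+(US)_y=0,\qquad U^2k=G-F.
\end{equation}
In the von Mises variables $(t,\psi)$, where $\psi=\int_0^yU$, the operator $\cD$ is $\p_t$. We have $F_y=ag_y-2g$ and $\int_y^1F=a\Omega$. For smooth solutions, $[\cD,\p_y]=k\p_y$ gives
\begin{equation}\label{ids}
 \cD U=Uk,\quad\cD\Omega=-\frac{F_y}U,\quad\cD g=\Bigl(\frac{F_y}U\Bigr)_y+kg,\quad\cD F=\Bigl(\frac{aF_y}U\Bigr)_y+g(ak-S).
\end{equation}

\begin{proposition}[The profile]\label{profile}
For $u_0\in\mathcal A(\delta,M)$, system \eqref{BL} has a global solution with $\Omega,g,G\ge0$ and $U\le2$. For each $N$,
\begin{gather}
 U\sim\min\{y/h,1\},\qquad h\Omega+h^2F\lesssim_N(1+y/h)^{-N},\label{P1}\\
 \|Uk(t)\|^2+\int_t^\infty\bigl(\|\sqrt{aU}k_y\|^2+h^{-2}\|k\|^2\bigr)\lesssim h(t)^{-3}e^{-t/4}.\label{P2}
\end{gather}
Moreover $\frac12\p_tU(t,1)^2\ge2-U(t,1)$, and $|U-2y|\lesssim ye^{-t/8}$ for $t\ge1$.
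\end{proposition}

\begin{proof}
\emph{Step 1: a moving wall.} We first impose $U(t,0)=\beta>0$. The condition $\int_0^1k=0$ means that
\begin{equation}\label{G}
 G=\int_0^1FU^{-2}dy\Big/\int_0^1U^{-2}dy,
\end{equation}
and the equation at the wall requires $G=F(t,0)$. Let $\Theta(y)=a^{-1}\int_y^1U^{-2}$, which is strictly decreasing if $U$ is strictly increasing. Since $aF_y=(a^2g)_y$, two integrations by parts show that $G=F(0)$ is equivalent to
\begin{equation}\label{compat}
 g(0)\Theta(0)=-\int_0^1a^2g\,\Theta_y\,dy.
\end{equation}

To prepare the datum, add a small positive multiple of $1+2y-y^2/2$ to $u_0$, so that $U,\Omega,g>0$. On a much shorter interval next to the wall, use a cutoff to interpolate between $g$ and a constant $c_0\in[0,\max g]$, keeping $U(0)$ and $\Omega(1)$ fixed. The two sides of \eqref{compat} are in opposite order for $c_0=0$ and for $c_0=\max g$, so some $c_0>0$ gives equality. Finally divide by the flux, and call the wall value $\beta$. These data tend to $u_0$ as $\beta\to0$, and satisfy $F\lesssim\delta^{-2}e^{-y/\delta}$.

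By \eqref{data}, $u_0\sim\min\{y/\delta,1\}$, and $F_0=-(au_0')'$ satisfies
\begin{equation}\label{d0}
 \|(F_0-F_0(0))/u_0\|^2\lesssim\delta^{-3}.
\end{equation}
The number \eqref{G} minimizes $\|(F-G)/U\|$, and the interpolation changes $F$ as little as we wish in $L^2$. Hence $\|Uk\|^2\lesssim\delta^{-3}$ at $t=0$.

Write $\psi=1-|z|^2/4$ with $z\in B$. The problem becomes
\[
 U_t=\operatorname{div}_z(AU\nabla_zU)+G/U,\qquad A(z)=\int_0^1\frac{ds}{U(\sqrt s\,z)},\qquad U|_{\p B}=\beta,
\]
and $a=(1-\psi)A$. The choice \eqref{G} preserves $a=1$ at the wall. After an integration by parts, $G$ is a smooth functional of $U\in C^1$. The nonlocal terms are therefore of first order, and the equation is uniformly parabolic. Schauder estimates \cite{LSU} and a contraction give a local solution in $C^{1+\alpha/2,2+\alpha}$. It is smooth for $t>0$, and smooth in $z$ up to $t=0$ away from the wall. It continues as long as $U$, $1/U$ and $F$ stay bounded.

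\emph{Step 2: concavity.} Suppose that $g$ first vanishes at a time $t_1>0$. On the axis $U\Omega_t=2g\ge0$ up to that time, so $\Omega>0$. The equation for $g$ in \eqref{ids} is a linear parabolic equation for a radial function on a ball of $\mathbb R^6$, where the Laplacian is $a\p_y^2-3\p_y$. The strong maximum principle gives $g(t_1,y)>0$ for $y>0$. Then \eqref{compat} gives $g(t_1,0)>0$, a contradiction.

Write $\Omega_0=\Omega(t,0)$. Concavity and $\int_0^1U=1$ now give
\[
 \beta\le U\le2,\qquad G\ge\Omega_0\ge\Omega>0,\qquad\Omega_0\ge2(1-\beta).
\]

\emph{Step 3: the upper bound.} Let $F_*(t)=\max_yF$. By \eqref{G} and $G=F(t,0)$, the maximum is attained at some $y_*>0$. Since $G\le F_*$ and $U$ is increasing, $k(y)\ge k(y_*)+(F_*-F(y))/4$ for $y\ge y_*$. Thus, at $y_*$,
\[
 ak-S=\int_{y_*}^1\bigl(k(y_*)-k(y)\bigr)dy\le-\frac a4\bigl(F_*-\Omega(y_*)\bigr).
\]
By \eqref{ids}, $F_*'\le-\frac14(F_*-\Omega_0)^2$ almost everywhere. In particular the solution is global. For $y\le1/2$ we have $2\ge U\ge\Omega_0y-F_*y^2$, so $\Omega_0\le3\sqrt{F_*}$ when $F_*\ge4$. Hence $F_*'\le-F_*^2/16$ when $F_*\ge36$, and
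\[
 F\lesssim h^{-2},\qquad\Omega\lesssim h^{-1}.
\]

\emph{Step 4: the lower bound and decay.} The function $w=U^2/2$ is increasing and concave in $\psi$, and $\cD w\ge-F$. Since $\int F\,d\psi\le2\Omega_0$, for $t\le1$ we get
\[
 \int_0^1\bigl(w(0,\psi)-w(t,\psi)\bigr)_+d\psi\lesssim h(t).
\]
Also $w(0,\psi)\gtrsim1$ for $\psi\ge\delta$. If $h$ is small, there is therefore $\psi_1\lesssim h$ with $w(t,\psi_1)\gtrsim1$. By concavity of $w$, this point has $y=\int_0^{\psi_1}d\psi/U\lesssim h$. Concavity of $U$ then gives $U\gtrsim\min\{y/h,1\}$. If $h\gtrsim1$, this bound follows from $U\ge y$.

Integration of \eqref{BL} gives $G=\frac d{dt}\|U\|^2+\Omega_0$, so $\int_0^1G\,dt\lesssim1$. We also have $ak-S\le a(G+\Omega)/U^2$. On $\{\psi\ge C_N\ell(t)\}$, with $C_N$ large, \eqref{ids} therefore yields
\[
 \cD F\le aUF_{\psi\psi}-F_\psi+CGF.
\]
For $N>2$, the function $\ell^{N-2}\psi^{-N}\exp(C\int_0^tG)$ is a supersolution there. A multiple of it dominates $F$ on the parabolic boundary. This proves the decay of $F$ in \eqref{P1}, and that of $\Omega=a^{-1}\int_y^1F$ follows.

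\emph{Step 5: the energy.} Applying $\cD$ to $U^2k=G-F$ gives
\[
 U^2\cD k+2U^2k^2=\bigl(a(Uk_y+2\Omega k)\bigr)_y-g(ak-S)+G'.
\]
Let $\mathcal E=\|Uk\|^2$ and $Q=\|\sqrt{aU}k_y\|^2$. Multiply by $k$, and use $\int k=0$, $k(t,0)=0$ and \eqref{BL2}:
\[
 \tfrac12\mathcal E'+Q+\int\bigl(\tfrac32G+\tfrac12ag-\tfrac12\Omega\bigr)k^2=\int gSk.
\]
Since $S^2\le ya\|k\|^2$ and $\int yg\le\Omega_0$, the right side is at most $\frac12\int agk^2+\frac12\Omega_0\|k\|^2$. Consequently
\begin{equation}\label{Edec}
 \mathcal E'+2Q+\Omega_0\|k\|^2\le0.
\end{equation}
Hardy's inequality and the lower bound for $U$ give $\|k\|^2\lesssim h^2Q+\mathcal E$, and so
\[
 \mathcal E=-\int Fk\lesssim h^{-3/2}\bigl(h\sqrt Q+\sqrt{\mathcal E}\bigr).
\]
If $h^3\mathcal E$ is large, then $Q\gtrsim h\mathcal E^2$, and \eqref{Edec} gives $(h^3\mathcal E)'<0$. Hence $\mathcal E\lesssim h^{-3}$. Since also $\mathcal E'\le-\mathcal E/4$, integration of \eqref{Edec} proves \eqref{P2}.

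\emph{Step 6: the limit.} As $\beta\to0$, $U$ is uniformly Lipschitz in $y$ and $U_t=Uk-\Omega S$ is bounded in $L^2$. Along a subsequence, $U$ converges locally uniformly and $k,F,G$ converge weakly. The limit solves \eqref{BL} and satisfies \eqref{P1} and \eqref{P2}. The axis inequality is the limit of $UU_t=G-\Omega(t,1)\ge2(1-\beta)-U(t,1)$. Finally, $U-2y$ vanishes on $\p B$ and has mean zero, and for $t\ge1$ its Laplacian is within $Ce^{-t/8}$ of a constant in $L^2$. Thus $\|U-2y\|_{H^2(B)}\lesssim e^{-t/8}$. By radial symmetry this norm controls $\sup|U-2y|/y$.
\end{proof}

\subsection{Uniqueness and limits}

We also need \eqref{BL2} on the half-line $y>0$, with $a=1$, $G=0$ and $U(t,\infty)=1$. This is the classical Prandtl equation. In the pipe we always require $\int_0^1U=1$. In either geometry, a continuous solution on $0<t\le T$ with $S(t,0)=0$ is \emph{regular of thickness} $\delta\ge0$ if, for some $C$,
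\[
 C^{-1}\le\frac U{\min\{y/\ell,1\}}\le C,\qquad\ell|U_y|\le C(1+y/\ell)^{-4},\qquad F,k\in L^2_{\rm loc}\bigl((0,T];L^2_y\bigr).
\]
For $\delta>0$ we also require continuity up to $t=0$. For $\delta=0$ these bounds force the initial value $1$. We call the solution \emph{concave} if $\Omega,g,G\ge0$ and $yF\le C/\ell$.

\begin{lemma}[Uniqueness]\label{uniq}
Two regular solutions with the same thickness and initial value coincide, provided one of them is concave.
\end{lemma}

\begin{proof}
Let $\tilde U$ be the concave solution and $U$ the other one. We compare them at equal values of $(t,\psi)$. Let $\lambda=U/\tilde U$, which is bounded above and below, and put
\[
 \mathcal H=\int\frac{(U-\tilde U)^2}{2\tilde U}\,d\psi=\frac12\int\tilde U^2(\lambda-1)^2\,d\tilde y.
\]
Below, primes and unmarked integrals refer to $\tilde y$. Near the wall, $\sqrt\psi$ is a bi-Lipschitz function of $y$ and of $\tilde y$, and $U^2/(2\psi)$ is the mean of $\Omega$ over $(0,\psi)$. So $\lambda'\in L^2$ for almost every $t$, and the wall value satisfies $\lambda_0^2=\Omega_0/\tilde\Omega_0$. In the pipe, $\int(1-1/\lambda)=0$. The equation $U\cD U=G+U(a\Omega)_\psi$ therefore gives
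\[
 \frac{d\mathcal H}{dt}=\int(a\Omega)'(\lambda-1)+\frac12\int(\tilde G-\tilde F)(1-\lambda^2).
\]
Integrate by parts, insert $\Omega=\lambda^2\tilde\Omega+\tilde U\lambda\lambda'$, and integrate by parts once more. With $P(\lambda)=(\lambda-1)^2(2\lambda+1)$ and $b=a-\tilde a$, we find
\begin{align*}
 \frac{d\mathcal H}{dt}={}&-\int a\tilde U\lambda\lambda'^2-\frac13\tilde\Omega_0P(\lambda_0)-\frac16\int\tilde FP(\lambda)\\
 &-\tilde G\int\Bigl(\frac{\lambda^2}2+\frac1\lambda-\frac32\Bigr)+\frac13\int(b'\tilde\Omega-b\tilde g)(\lambda^3-1).
\end{align*}
The first four terms are nonpositive. On the half-line $b=0$. In the pipe, $b'=1-1/\lambda$ and $b$ vanishes at both ends. Hardy's inequality for $b/(\tilde y\tilde a)$ and the bound $\tilde y\tilde a\tilde g\le\tilde y\tilde F\le C/\ell$ show that the last term is at most $C\ell^{-1}\int(\lambda-1)^2$. For each $\xi>0$,
\[
 \int(\lambda-1)^2\le\xi\ell^2\int a\tilde U\lambda'^2+C_\xi\mathcal H,
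\]
by Hardy's inequality on a short interval at the wall. Hence $d\mathcal H/dt\le C\mathcal H/\ell$. The function $1/\ell$ is integrable, and $\mathcal H\to0$ as $t\to0$ by dominated convergence. Thus $\mathcal H=0$.
\end{proof}

\begin{lemma}[Compactness]\label{compact}
Let $U_n$ be profiles with data in $\mathcal A(\delta_n,M)$.
\begin{enumerate}
\item If $\delta_n\to\bar\delta$, a subsequence converges to a concave regular solution of thickness $\bar\delta$ in the pipe.
\item If $h_n\to0$ and $\delta_n/h_n\to\bar\delta<\infty$, a subsequence of $U_n(h_n^2t,h_ny)$ converges to a concave regular solution of thickness $\bar\delta$ on the half-line.
\end{enumerate}
The ratio to the limit tends to one uniformly in $y$, locally uniformly on $\{t\ge0:\bar\delta^2+t>0\}$.
\end{lemma}

\begin{proof}
The bounds \eqref{P1} and \eqref{P2} are preserved by the rescaling. On the stated time intervals they bound $U_t$ in $L^2$, $U_y$ in $L^\infty$, and $U_{yy}$ in $L^\infty$ near the wall. So $U/\min\{y,1\}$ is equicontinuous. The tails are controlled by \eqref{P1} and by $U(t,1)-1=\int y\Omega\lesssim h$. We pass to the limit in \eqref{BL2} as in Step~6 above. On the half-line, $G=U^2k+F\in L^2_y$ forces $G=0$.
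\end{proof}

Together, these two lemmas show that $U/y$ depends continuously on the datum while $\delta$ stays away from zero. They also show that, as $\delta\to0$, all profiles converge to the unique regular solution $U^*$ of thickness zero in the pipe. It satisfies the estimates of Proposition~\ref{profile} with $\delta=0$. On the half-line, the regular solution of thickness zero is the Blasius solution $f'(y/\sqrt t)$.

\section{Preliminary estimates}\label{sec:prelim}

\subsection{Admissible solutions in a finite pipe}

Fix $L\ge2/\e$. Put $\Psi=\int_0^yu$ and $\Gamma=(\Psi-y)/a$. We regard $\Gamma$ as a radial function on $(0,L)\times B_4$, where $B_4\subset\mathbb R^4$ is the ball of radius two. The Laplacian there is $\Delta_5=\p_x^2+a\p_y^2-2\p_y$. With $\omega=\Delta_5\Gamma$,
\[
 u=1-\Gamma-\tfrac r2\Gamma_r,\qquad\bu'=\tfrac12x'\Gamma_x,\qquad\varpi:=\p_x\bu'-\nabla'u=\tfrac12x'\omega.
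\]
Let $\Gamma_0$, $\omega_0=u_0'$ and $\varpi_0$ correspond to the shear flow $u_0\be$, and put $\gamma=\Gamma-\Gamma_0$. We consider
\begin{equation}\label{trunc}
\left\{\begin{aligned}
 &\e\Delta_5\omega=\bu\cdot\nabla\omega,\qquad\gamma=\gamma_r=0\ \text{ at }r=2,\\
 &\gamma=\gamma_{xx}=0\ \text{ at }x=0,\qquad\gamma_x=\gamma_{xxx}=0\ \text{ at }x=L.
\end{aligned}\right.
\end{equation}
This is equivalent to the first three lines of \eqref{NS}, with $\bu'=\p_x^2\bu'=0$ at the outlet. We extend $\gamma$ oddly across $x=0$ and evenly across $x=L$. A solution is understood to have $\gamma\in W^{4,p}$ for every $p<\infty$. Then $\bu\in W^{3,p}$ for every $p<\infty$.

\paragraph{Local variables.} Given $x_0\in[0,L]$, let $h=h(\e x_0)$ and $\eta=\e/h\le\e/\delta$. We move the origin to $x_0$ and divide $x$, $x'$ and $y$ by $h$, keeping the same letters. The viscosity becomes $\eta$, and now $0\le y\le1/h$ and $a=1-hy$. On a cross-section, $dy=h\,dx'/(4\pi)$ and $|\nabla'y|=\sqrt a$. We set $t=\eta x$, so that
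\[
 \nabla=(\p_x,\nabla')=(\eta\p_t,\nabla').
\]
The vorticity and the profile quantities are rescaled accordingly. Let $I_\alpha$ be the part of $\{|t|\le\alpha\}$ that lies in the pipe. The interval $I_{1/2}$ contains at most one end, and on it the thickness is comparable to $h$. Define
\[
 \bv=\bu'/\eta,\qquad\sigma=\bv/u,\qquad\sd=\min\{y,1\},\qquad\sw=1+y,\qquad[f]=\|\sqrt{\sw}f\|,
\]
and the following functions of $t$:
\begin{gather*}
 E=\|\sd\nabla\sigma\|,\qquad D_0=E+\|\sqrt{\sd}\,\nabla^2\sigma\|,\qquad D=D_0+\|\nabla\bv\|+\|\sw\nabla^2\bv\|,\\
 m_1=\eta[\nabla\bv]+\eta[\nabla^2\bv],\qquad m=m_1+\|\sw^2\varpi\|+\|\sw^2\nabla'\varpi\|.
\end{gather*}
Let $\cI$ be the value of $\|u\dv\sigma\|$ at the inlet, in the variables of $x_0=0$.

For $0<\theta\le1/4$ and $K\ge3$, we call a solution of \eqref{trunc} \emph{admissible} if
\begin{align}
 &|\bu-U(\e x,y)\be|\le\theta\,U(\e x,y),\label{A1}\\
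 &h(\e x)\,|\omega|\le K,\label{A2}\\
 &\cI\le K,\qquad\|D\|_{L^2(I_{1/4})}\le K\quad\text{for every }x_0.\label{A3}
\end{align}
The first two conditions are written in the original variables. From now on all solutions are admissible, and $\theta$ and $\e/\delta$ are small in terms of $M$ and $K$. No constant depends on $L$. In local variables, $u\sim\sd$ and $\eta|\sigma|\le2\theta$. By Hardy's inequality $\sigma\in W^{2,p}$, and $\sigma$ vanishes on the wall and at the outlet.

Let $\cN=\|D\|_{L^2(I_{1/2})}$, with $\cI$ added if $I_{1/2}$ contains the inlet. A covering of $I_{1/2}$ gives $\cN\lesssim K$.

\paragraph{The slope equation.} Incompressibility and the definition of $\varpi$ give
\begin{equation}\label{kin}
 \p_t\bu=(-\dv\bv,\p_x\bv),\qquad\nabla'u=\eta\p_x\bv-\varpi,\qquad\p_t\varpi=\Delta\bv.
\end{equation}
In particular $[\nabla\bu]+[\nabla^2\bu]\lesssim m$. A direct computation gives
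\[
 \eta^{-1}\bu\cdot\nabla\bu=\bigl(-u^2\dv\sigma,\ u^2\p_x\sigma+\bn\bigr),\qquad\bn=-u\,\bu'\,\frac{\sigma^r}r=-\eta\,\bv\,\frac{v^r}r.
\]
The curl of the momentum equation is therefore
\begin{equation}\label{slope}
 \nabla'(u^2\dv\sigma)+\p_x(u^2\p_x\sigma+\bn)=\Delta\varpi.
\end{equation}
Since $|\sigma|/r\le|\nabla'\sigma|$, we have
\begin{equation}\label{nb}
 |\bn|\lesssim\theta u^2|\nabla'\sigma|,\qquad|\p_t\bn|\lesssim u|\nabla\sigma||\nabla\bv|.
\end{equation}

\subsection{The core}

\begin{lemma}\label{core}
In the original variables, with $h=h(\e x)$,
\begin{gather}
 h|\omega|\le C_K(1+y/h)^{-50},\qquad|\bu-\be|\le C_K\frac{h+\sqrt{\e y}}y,\label{C1}\\
 |\nabla^j(\bu-\be)|\le C_K\sqrt\e\,y^{-1/2-j}\qquad\text{if }y\ge h^2/(2\e),\quad j=0,1,2.\label{C2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\ell=\ell(\e x)$, and consider the region $\{\Psi>R\ell\}$ with $R$ large. It does not meet the outlet, and on it $u\gtrsim1$, $\Psi\sim y$ and $\ell\sim h$. We have $\bu\cdot\nabla\Psi=0$, $|\nabla\Psi|\lesssim1$ and $\Delta_5\Psi=a\omega-2u$. For $b=\ell^{49}\Psi^{-50}$ it follows that
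\[
 \bu\cdot\nabla b-\e\Delta_5b\ge\frac{\e b}{\ell^2}\Bigl(c-\frac{CK}R-\frac{C\e}\delta\Bigr)>0.
\]
By \eqref{A2} and \eqref{data}, $|\omega|\le C_Kb$ on the boundary of the region, and hence inside it. Outside it $y\le C_Kh$. This proves the first bound.

Next let $\varphi=hy/(h+y)$. It is nondecreasing and concave in $x$, and so $-\Delta_5\varphi\ge2h^2/(h+y)^3$. Since $|\Gamma_0|\lesssim\min\{y,\delta\}$, the maximum principle gives $|\Gamma|\le C_K\varphi\le C_Kh$. Consider the five-dimensional ball of radius $y/4$ about a given point, using the reflections of $\gamma$ if necessary. With $\hat h=h+\sqrt{\e y}$, on this ball $|\gamma|\le C_K\hat h$ and $|\Delta_5\gamma|\le C_K\hat h/y^2$. The gradient estimate for Poisson's equation and $|u_0-1|\lesssim\delta/y$ give the second bound.

If $y\ge h^2/(2\e)$, then $\hat h\lesssim\sqrt{\e y}$ and $y/\e$ is large. On the ball, $\omega$ and $\e^j\nabla^j\omega_0$, $j\le2$, are bounded by $C_Ky^{-1}(\e/y)^{24}$. The equation for $\omega$ has bounded drift. So $W^{2,p}$ estimates for $\omega-\omega_0$ on balls of radius $\e$ bound the $C^{1,1/2}$ norm of $\Delta_5\gamma$, scaled to radius $y$, by $C_Ky^{-1}(\e/y)^{22}$. Schauder estimates for $\gamma$ now give \eqref{C2}.
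\end{proof}

In local variables, \eqref{C2} gives $|\nabla^j\bv|+|\nabla^j\sigma|\le C_K\eta^{-1/2}y^{-1/2-j}$ for $y\ge1/\eta$. Thus
\begin{equation}\label{far}
 \text{the region }y\ge1/\eta\text{ contributes at most }C_K\sqrt\eta\text{ to }D,\ m_1\text{ and }\cI.
\end{equation}
A \emph{cutoff} will mean a smooth function $\rho=\chi(t)\chi_1(\eta y)$, with $0\le\chi,\chi_1\le1$, where $\chi$ is supported in $|t|<1/2$, $\chi_1=1$ on $[0,1]$, and $\chi_1=0$ on $[2,\infty)$. It satisfies $|\nabla^j\rho|\lesssim\eta^j$ for $j=1,2$, because $\chi_1(\eta y)$ is constant unless $h\le\eta$. By \eqref{C1}, $\eta|\sigma|\le\min\{2\theta,C_K/y\}$ for $y\le2/\eta$. Hence
\begin{equation}\label{smallslope}
 \eta\|\sigma\|_{L^2(y\le2/\eta)}\le C_K\sqrt\theta.
\end{equation}

\subsection{Inequalities on a cross-section}

\begin{lemma}\label{slice}
For radial fields $\zeta$ and radial functions $\varphi$,
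\begin{equation}\label{radial}
 \|\sd\nabla'\zeta\|\lesssim\|\sd\dv\zeta\|,\qquad\|\nabla'^3\varphi\|\lesssim\|\nabla'\Delta'\varphi\|.
\end{equation}
For $-1/2<\alpha\le1$ and any axisymmetric tensor field $f$,
\begin{gather}
 \|\sd^\alpha\nabla\sigma\|\lesssim E^{\frac{1+2\alpha}3}D_0^{\frac{2-2\alpha}3},\qquad|\sigma|\lesssim\sqrt y\,\|\nabla\sigma\|,\label{S1}\\
 \|f\sigma/\sqrt{\sd}\|\lesssim[f]E^{\frac13}D_0^{\frac23},\qquad\|f\nabla\sigma\|\lesssim([f]+[\nabla'f])E^{\frac13}D_0^{\frac23},\label{S2}\\
 \int|f||\nabla\sigma|^2dy\lesssim[f]E^{\frac13}D_0^{\frac53},\label{S3}\\
 \int u|\nabla\bv||\nabla\sigma|^2dy\lesssim(1+m)E^2D+E^{\frac95}D^{\frac65}.\label{S4}
\end{gather}
If $f$ vanishes on the wall, the second bound in \eqref{S2} also holds for $\|f\nabla\sigma/\sqrt{\sd}\|$. The bounds \eqref{S1}--\eqref{S3} hold for any radial field vanishing on the wall, with its own $E$ and $D_0$.
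\end{lemma}

\begin{proof}
The quantity $2\zeta^r/r$ is the mean of $\dv\zeta$ over $(y,1/h)$, and $\sd$ is nondecreasing. Also $\varphi_{rr}-\varphi_r/r=r^{-2}\int_0^rs^2(\Delta'\varphi)_r\,ds$. Hardy's inequality gives \eqref{radial}. The bound for $|\sigma|$ follows by integrating $\dv\sigma$ from the wall if $a\ge1/2$, and from the axis otherwise. For the other bounds, let $Z=|\nabla\sigma|$ and split the section into three parts.

\emph{The region $y\le1/4$.} Put $\xi=\frac14(E/D_0)^{2/3}$. Each interval $(s,2s)$ with $s\le1/4$ contains a point at which $Z\le s^{-3/2}E$. Moreover $|Z(y)-Z(y')|\lesssim|\log(y/y')|^{1/2}D_0$ for $y,y'\le1/2$. Taking $s=\max\{y,\xi\}$, we obtain $Z\lesssim D_0(1+\log_+(\xi/y))^{1/2}$. Split each integral at $y=\xi$, and use $\int y^2Z^2\le E^2\sim\xi^3D_0^2$ on the upper part. This gives
\[
 \int y^{2\alpha}Z^2\lesssim\xi^{1+2\alpha}D_0^2,\quad|\sigma|\lesssim\int Z\lesssim\xi D_0,\quad\int Z^4\lesssim\xi D_0^4,\quad\int y^2Z^3\lesssim\xi^3D_0^3.
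\]
In this region $|f|\lesssim[f]+[\nabla'f]$, with an extra factor $\sqrt y$ if $f$ vanishes on the wall. In particular $|\nabla\bv|\lesssim yZ+m|\sigma|$. All the bounds follow.

\emph{The region $1/4\le y\le1/(2h)$.} Here $\sd\sim1$. The one-dimensional Sobolev inequality gives $|f|\lesssim[f]+[\nabla'f]$, $Z\lesssim D_0$ and $|\nabla\bv|\lesssim D$, which suffices.

\emph{The region $y\ge1/(2h)$.} This is a disc of radius $\sqrt2/h$, on which $\sd\sim1$ and $\sw\sim1/h$. For $2\le p<\infty$, the two-dimensional Gagliardo--Nirenberg and Sobolev inequalities read
\begin{equation}\label{axis}
 \|f\|_{L^p(dy)}\lesssim h^{\frac1p-\frac12}\|f\|^{\frac2p}(\|f\|+\|\nabla'f\|)^{1-\frac2p},\qquad
 \|f\|_{L^p(dy)}\lesssim h^{\frac12-\frac1p}(\|f\|+\|\sw\nabla'f\|).
\end{equation}
For \eqref{S2} and \eqref{S3}, use the first with $p=4$; the weight in $[f]$ cancels the factor $h^{-1/2}$. For \eqref{S4}, use the first for $\nabla\sigma$ with $p=20/9$ and the second for $\nabla\bv$ with $p=10$. The resulting power of $h$ is positive.
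\end{proof}

\section{Regularity of admissible solutions}\label{sec:reg}

We work in local variables, on any fixed interval $I_\alpha$ with $1/4\le\alpha<1/2$. For a function of $t$ we write $f^\tau=f(\cdot+\tau)-f$.

\begin{lemma}[The vorticity]\label{vort}
We have
\[
 \|\nabla^3\bu\|_2+\sup_t\bigl(m_1+\|\nabla\varpi\|\bigr)+\|m\|_{L^{20}}\le C_K,\qquad\|(\nabla\varpi)^\tau\|_2\le C_K|\tau|^{1/2},
\]
and $\|m_1\|_{L^2}+\sup_t\eta[\nabla\bv]\le C_K\sqrt\eta$.
\end{lemma}

\begin{proof}
The bound for $\|m_1\|_{L^2}$ follows from \eqref{A3} and \eqref{far}. Let $X$ be the supremum over $x_0$ of $\|\nabla^3\bu\|_2$ on $I_{1/4}$. It is finite. We use
\begin{equation}\label{ftc}
 \sup_t\|f\|^2\lesssim\|f\|_2^2+\iint|f||\p_tf|,
\end{equation}
together with $\eta\p_t=\p_x$ and $\eta\bv=\bu'$. On $I_{1/2}$ this gives $\sup\eta[\nabla\bv]\le C_K\sqrt\eta$ and $\sup m_1^2\le C_K(1+X)$. By \eqref{kin}--\eqref{nb},
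\[
 |\Delta\varpi|\lesssim u|\nabla^2\sigma|+(|\varpi|+\eta|\nabla\bv|)\,u|\nabla\sigma|.
\]
Hence \eqref{C1} and \eqref{S2} give $\|\Delta\varpi\|\le C_K(1+m_1)D$.

The reflected field $\bu'$ satisfies $\Delta^2\bu'=\p_x\Delta\varpi$ and vanishes on the wall together with its gradient. Apply the local $H^3$ estimate for the clamped biharmonic equation \cite{ADN} on unit balls, subtracting an affine function in interior balls, and sum. We get
\begin{equation}\label{H3}
 \|\nabla^3\bu'\|_2\lesssim\|\Delta\varpi\|_2+\|\nabla^2\bu'\|_2+\|\Delta\varpi_0\|.
\end{equation}
The right side is taken over $I_{1/2}$. The last term appears only if this interval contains the inlet, and it is then bounded by \eqref{data}. The third derivatives of $u$ obey the same bound, by \eqref{radial} and the identities
\[
 \p_xu=-\dv\bu',\qquad\nabla'\Delta'u=\p_x\Delta'\bu'+\p_x\Delta\bu'-\Delta\varpi.
\]
Thus $X\le C_K(1+\sqrt X)$, so $X$ and $m_1$ are bounded.

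Now $\varpi$ is bounded in $H^1_tL^2\cap L^2_tH^2$. By the trace and interpolation theorems, $\nabla'\varpi$ is bounded in $L^\infty_tL^2\cap H^{1/2}_tL^2$. The constants are uniform for discs of radius at least two. For $f=\p_x\varpi=\eta\Delta\bv$, we have $\|f\|_2\|\p_tf\|_2\le C_K$, which gives the same two bounds. Finally, interpolation on unit discs and \eqref{C1} give
\[
 \|\sw^{20}\nabla'\varpi\|^2\lesssim\|\sw^{40}\varpi\|\bigl(\|\varpi\|+\|\nabla'^2\varpi\|\bigr)\le C_K\bigl(1+\|\nabla^3\bu\|\bigr).
\]
The inequality $\|\sw^2f\|\le\|\sw^{20}f\|^{1/10}\|f\|^{9/10}$ then bounds $m$ in $L^{20}$.
\end{proof}

\begin{lemma}[The inlet]\label{inlet}
If $I_{1/2}$ contains the inlet, then $\|\p_x\sigma\|_{\inl}\le C_K(\theta+\eta^{1/6})\cN$.
\end{lemma}

\begin{proof}
By \eqref{ftc} and \eqref{S1} with $\alpha=-3/10$, we have $\|\sd^{1/10}\nabla\sigma\|_{\inl}\lesssim\eta^{-1/2}\cN$. By \eqref{radial}, $\|\sd\nabla'\sigma\|_{\inl}\lesssim\cI$. H\"older's inequality gives
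\[
 J:=\|\sd^{1/4}\nabla'\sigma\|_{\inl}\lesssim\eta^{-5/12}\cN,\qquad\text{and also}\qquad|\sigma|\lesssim\sd^{1/4}\sw^{1/2}J.
\]
At the inlet $\p_x\bv=0$, so $\p_x\sigma=\eta\,\sigma\dv(u_0\sigma)/u_0$. Therefore
\[
 |\p_x\sigma|\lesssim\eta|\sigma||\nabla'\sigma|+\eta\,y^{-1}\sw^{-2}|\sigma|^2.
\]
In the first term, use $\eta|\sigma|\le2\theta$ for $y\ge1/4$. Elsewhere use the pointwise bound for $\sigma$ and Hardy's inequality $\|y^{-3/4}\sigma\|_{L^2(y<1/4)}\lesssim J$. The result is $\|\p_x\sigma\|_{\inl}\lesssim\theta\cI+\eta J^2$.
\end{proof}

Define
\[
 \mathfrak a(\phi,\zeta)=\iint u^2\bigl(\dv\phi\,\dv\zeta+\p_x\phi\cdot\p_x\zeta\bigr).
\]
Let $\rho$ be a cutoff, and let $\zeta$ be a radial field vanishing on the wall and at the outlet. Equation \eqref{slope} gives
\begin{equation}\label{weak}
 \mathfrak a(\sigma,\rho\zeta)+\iint\bn\cdot\p_x(\rho\zeta)=\iint\nabla\varpi:\nabla(\rho\zeta)+\eta(\mathbf b,\rho\zeta)_{\inl}.
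\end{equation}
Here $\mathbf b$ is the inlet value of $\p_x\varpi-u^2\p_x\sigma-\bn$, or zero if $I_{1/2}$ does not contain the inlet. The last two lemmas give $\|\mathbf b\|\le C_K$.

\begin{proposition}[Higher integrability]\label{gain}
For each $p<5$, $\|E\|_{L^p(I_{2/5})}\le C_{K,p}$.
\end{proposition}

\begin{proof}
Take a cutoff with $\chi=1$ on $I_{2/5}$, and put $\phi=\rho\sigma$. The inlet term in \eqref{weak} equals $-\iint\mathbf b\cdot\p_x(\rho\zeta)$. Moving $\rho$ onto $\sigma$, we obtain
\begin{equation}\label{weak2}
 \mathfrak a(\phi,\zeta)=\iint u\,\frac{\phi^r}r\,\bu'\cdot\p_x\zeta+\iint\mathbf g:\nabla\zeta+\eta\iint\mathbf f\cdot\zeta.
\end{equation}
Here $|\mathbf f|\lesssim|\nabla\sigma|+|\nabla\varpi|+|\mathbf b|$. The tensor $\mathbf g$ is a combination of $\rho\nabla\varpi$, $\rho\mathbf b$ and $(\eta^{-1}\nabla\rho)u\bu'$. The last of these has norm $\lesssim\cN$ in $H^1_tL^2$, by \eqref{kin} and \eqref{S1}.

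Extend $\phi$ evenly across the inlet and oddly across the outlet, and extend $u$ evenly. With the corresponding parities for the other terms, \eqref{weak2} holds for test fields on the whole line. The extension of $\mathbf g$ may jump at an end, but $\sup_t\|\mathbf g\|$ is bounded. By Lemma~\ref{vort},
\[
 \mathcal B:=\cN+\|\mathbf f\|_2+\sup_\tau|\tau|^{-1/2}\|\mathbf g^\tau\|_2\le C_K.
\]
Put
\[
 A_\tau=\|\sd\nabla\phi^\tau\|_2,\qquad X=\|\sd\nabla\phi\|_2+\sup_{\tau>0}\tau^{-3/10}A_\tau,\qquad Z(t)=\|\sd\nabla\phi(t)\|.
\]
The number $X$ is finite because $\phi$ is piecewise in $H^2$. Differences of averages over dyadic lengths give $Z=\sum_{j\ge0}Z_j$, with $\|Z_j\|_{L^2}\lesssim2^{-3j/10}X$ and $\|Z_j\|_{L^\infty}\lesssim2^{j/5}X$. Summation yields
\begin{equation}\label{besov}
 \|Z\|_{L^p}\lesssim X\quad(2\le p<5),\qquad\|Z\|_{L^2(I)}\lesssim|I|^{3/10}X\quad\text{for every interval }I.
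\end{equation}

For small $\tau>0$, test \eqref{weak2} with $\zeta=(\phi^\tau)^{-\tau}$. By \eqref{radial}, the principal term is at least $cA_\tau^2$. There are three kinds of errors.

First, a difference may fall on a coefficient. By \eqref{kin}, $\|\bu^\tau\|+\|\sw\nabla'\bu^\tau\|\le C_K\tau^{1/2}$ on each section. Use the one-dimensional Sobolev inequality for $a\ge1/2$, and both inequalities \eqref{axis} with $p=4$ for $a\le1/2$. They give $\|\bu^\tau\nabla\phi\|_2\le C_K\tau^{1/2}\cN$. These terms contribute $C_K\tau^{1/2}\cN A_\tau$.

Second, the coefficient $u\bu'$ is $O(\theta\sd^2)$, and its extension jumps at the inlet. The rest of the first integral in \eqref{weak2} is therefore at most $C\theta(A_\tau+\|Z\|_{L^2(I)})A_\tau$, where $|I|=2\tau$. By \eqref{besov}, this is at most $C\theta\tau^{3/10}XA_\tau$.

Third, $\eta\|\zeta\|_2\le\tau\|\p_x\phi^\tau\|_2$, so the terms with $\mathbf f$ and $\mathbf g$ are at most $C\tau^{1/2}\mathcal B\|\nabla\phi^\tau\|_2$. By \eqref{S1} and H\"older's inequality in $t$, $\|\nabla\phi^\tau\|_2\lesssim A_\tau^{1/3}\cN^{2/3}$.

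Altogether,
\[
 A_\tau^2\le C_K\tau^{1/2}\bigl(\mathcal BA_\tau+\mathcal B^{5/3}A_\tau^{1/3}\bigr)+C\theta\tau^{3/10}XA_\tau.
\]
Hence $A_\tau\le\tau^{3/10}(C_K\mathcal B+C\theta X)$. This is trivial when $\tau$ is not small. Thus $X\le C_K\mathcal B$, and \eqref{besov} and \eqref{far} finish the proof.
\end{proof}

We call a station $x_0$ \emph{developed} if $\e x_0\ge1$, or if $u_0=2y$ and $\delta=1$. Put $\tilde\bu=\bu-\bu_P$.

\begin{lemma}[Linear bounds near Poiseuille flow]\label{linear}
At a developed station, on $I_{2/5}$,
\[
 \sup_t\sum_{j\le2}\|\nabla^j\tilde\bu\|+\|E\|_{L^{9/2}}\le C_K\cN,\qquad m\le C_K,\qquad D\le C_KD_0.
\]
\end{lemma}

\begin{proof}
Here $h\sim1$, so $\sw\sim1$ and the region $y\ge1/\eta$ is empty. Lemma~\ref{vort} gives $m\le C_K$, and \eqref{S2} applied to $\bv=u\sigma$ gives $D\le C_KD_0$. The last term of \eqref{H3} is absent or zero, so $\|\nabla^3\bu\|_2\le C_K\cN$. On each section $\tilde u$ is radial, vanishes on the wall and has mean zero. No nonzero polynomial of degree at most two has these properties, so $\|\tilde u\|_{H^3}\lesssim\|\nabla'^3u\|$.

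The vorticity $\tilde\varpi$ of $\tilde\bu$ therefore has norm at most $C_K\cN$ in $H^1_tL^2\cap L^2_tH^2$. The trace theorem, \eqref{ftc} and \eqref{kin} give the first bound. The vorticity of $\bu_P$ is linear in $x'$, so \eqref{weak} holds with $\tilde\varpi$ in place of $\varpi$. By Lemma~\ref{inlet}, the proof of Proposition~\ref{gain} then applies with $\mathcal B\le C_K\cN$.
\end{proof}

\section{Quotient estimates}\label{sec:quot}

\subsection{The energy inequality}

For a function $f$ vanishing on the wall, set
\[
 \mathcal Q[f]=-\Delta'f\,|\nabla\sigma|^2+\sum_i\sigma_i\,\nabla^2f:\nabla^2\sigma_i+\p_xf\,\p_x|\nabla\sigma|^2.
\]
Lemma~\ref{slice} gives
\begin{equation}\label{Q}
 \int|\mathcal Q[f]|\,dy\lesssim\bigl([\nabla f]+[\nabla^2f]\bigr)E^{1/3}D^{5/3}.
\end{equation}

\begin{lemma}\label{energy}
Let $\rho$ be a cutoff, and put $\bar\rho(t)=\sup_y(\eta^{-1}|\nabla\rho|+\eta^{-2}|\nabla^2\rho|)$. Then
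\begin{equation}\label{EN}
\begin{aligned}
 &\tfrac12\|\sqrt\rho\,u\dv\sigma\|_{\inl}^2+\iint\rho\bigl(u|\nabla^2\sigma|^2+\mathcal Q[u]\bigr)\\
 &\qquad\lesssim\iint\rho u|\nabla\bv||\nabla\sigma|^2+\int\bar\rho\,(E+\eta D)D\,dt+R_{\inl}.
\end{aligned}
\end{equation}
The inlet terms are absent if $\rho$ vanishes near the inlet. Otherwise, with $d_0=\|(F_0-F_0(0))/u_0\|$ and all norms taken at the inlet,
\[
 R_{\inl}=d_0\bigl(\cI+\|\sigma\nabla\rho\|\bigr)+\bigl(\|\p_x\sigma\|+\|\sigma\nabla\rho\|\bigr)\bigl(\|\p_x\sigma\|+\|\p_x^2\bu'\|\bigr).
\]
\end{lemma}

\begin{proof}
Put $\phi=\rho\sigma$, multiply \eqref{slope} by $\p_t\phi$, and integrate. Recall that $\phi=0$ on the wall and at the outlet. Apart from interior terms containing derivatives of $\rho$, the left side gives
\begin{align*}
 &\tfrac12\bigl(\rho u^2,(\dv\sigma)^2-|\p_x\sigma|^2\bigr)_{\inl}+\tfrac12\bigl(\rho u^2,|\p_x\sigma|^2\bigr)_{\rm out}-(u^2\p_x\sigma,\sigma\p_x\rho)_{\inl}\\
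 &\qquad+\iint\rho uu_t\bigl((\dv\sigma)^2+|\p_x\sigma|^2\bigr)+\iint\rho\,\p_t\bn\cdot\p_x\sigma.
\end{align*}
By \eqref{kin} and \eqref{nb}, the second line is bounded by the cubic term in \eqref{EN}.

Since $\p_t\varpi=\Delta\bv$, the right side gives
\begin{align*}
 \iint\Delta\varpi\cdot\p_t\phi&=(\nabla'\varpi,\nabla'\phi)_{\inl}+\iint\nabla\Delta\bv:\nabla\phi\\
 &=(F_0-F_0(0),\dv\phi)_{\inl}-(\p_x^2\bu',\p_x\phi)_{\inl}\\
 &\quad-\iint\nabla^2\bv:\nabla^2\phi-2\int_{y=0}\rho u_y|\nabla\sigma|^2dt.
\end{align*}
We used $\dv\varpi=F_0$ and $\p_x\bv=0$ at the inlet, $\p_x^2\bv=0$ at the outlet, $\bv_{rr}=2u_r\sigma_r$ on the wall, and $\int\dv\phi\,dy=0$. Next,
\[
 \nabla^2\bv:\nabla^2\sigma=u|\nabla^2\sigma|^2+\nabla u\cdot\nabla|\nabla\sigma|^2+\sum_i\sigma_i\nabla^2u:\nabla^2\sigma_i.
\]
Integrate the term $\rho\nabla'u\cdot\nabla'|\nabla\sigma|^2$ by parts. This produces $\mathcal Q[u]$ and cancels half of the wall term. The other half and the outlet term have the favorable sign, and we drop them.

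It remains to bound the interior terms containing derivatives of $\rho$. By \eqref{S1}, $\eta\|\sigma\|\lesssim D$ on the support of $\rho$. Those coming from the left side of \eqref{slope} are then at most $C\bar\rho ED$ on each section. Those coming from the right side are at most $C\eta\bar\rho D^2$. Here we also use $|\nabla u|\le1$ on the support of $\nabla'\rho$, which follows from \eqref{C2}.
\end{proof}

\subsection{Closure of the a priori estimate}

In this subsection $K$ is fixed. The symbol $o(1)$ denotes a quantity that tends to zero as $\theta+\e/\delta\to0$, uniformly over data in $\mathcal A(\delta,M)$, lengths, admissible solutions and stations $x_0$. To verify such a statement, we may take an arbitrary sequence of these objects and pass to subsequences. Put $\Lambda=\sup_{I_{1/2}}\|Uk\|$ in local variables. By \eqref{P2}, $\Lambda\lesssim e^{-\e x_0/8}$, and $\Lambda=0$ if $u_0=2y$.

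\begin{lemma}[Bounds independent of $K$]\label{strong}
On $I_{1/3}$,
\[
 \|m\|_{L^{18}}\lesssim1+o(1),\qquad\|E\|_{L^{9/2}}\lesssim\Lambda+o(1).
\]
\end{lemma}

\begin{proof}
We have $\nabla'\Delta'U=\nabla'(U^2k)$. So \eqref{P2}, \eqref{radial} and Lemma~\ref{vort} bound $\nabla'^3(u-U)$ in $L^2$. Since $|u-U|\le2\theta$, interpolation shows that $u-U\to0$ in $L^2_tH^2$ on bounded ranges of $y$. The tails are controlled by \eqref{P1}, \eqref{C1} and the bound for $\sw^{20}\nabla'\varpi$. With \eqref{kin} we obtain
\begin{equation}\label{vconv}
 \|\sw^2(\varpi+\nabla'U)\|_2+\|\sw^2\nabla'(\varpi+\nabla'U)\|_2+\|m_1\|_{L^2}=o(1).
\end{equation}
By \eqref{P1}, $(m-C)_+\to0$ in $L^2$ for some $C=C(M)$. As $m$ is bounded in $L^{20}$, the first claim follows.

Take a cutoff with $\chi=1$ on $I_{1/3}$, and let $A=\iint F\dv(\rho\sigma)$. We evaluate $A$ in three ways. First, \eqref{weak} with $\zeta=\sigma$, together with \eqref{nb}, \eqref{smallslope} and \eqref{vconv}, gives
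\[
 A=\iint\rho U^2\bigl((\dv\sigma)^2+|\p_x\sigma|^2\bigr)+o(1).
\]
Second, $F=G-U^2k$ gives
\[
 A=-\iint\rho U^2k\dv\sigma+o(1).
\]
Third, write $\dv\sigma=s_y$ with $s=\sigma\cdot\nabla'y$. Then $us-US=-\p_t\int_0^y(u-U)$ tends to zero in distributions. The functions $s$ and $S$ are locally bounded in $L^2$, and along a subsequence $U$ converges locally uniformly. Hence $\dv\sigma+k=(s-S)_y$ tends weakly to zero in $L^2$. Along the same subsequence $F=-\Delta'U$ converges strongly in $L^2$, by interpolation and decay. Since $\int k\,dy=0$,
\[
 A=-\iint\chi Fk+o(1)=\iint\chi U^2k^2+o(1).
\]
As $\rho\le\chi$, expanding the square now gives
\[
 \iint\rho U^2\bigl((\dv\sigma+k)^2+|\p_x\sigma|^2\bigr)\le A-2A+A+o(1)=o(1).
\]
By \eqref{radial} and \eqref{far}, $(E-C\Lambda)_+\to0$ in $L^2(I_{1/3})$ for some $C=C(M)$. Proposition~\ref{gain} upgrades this to convergence in $L^{9/2}$.
\end{proof}

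\begin{proposition}\label{close}
There is $K=K(M)$ such that, for $\theta$ and $\e/\delta$ small, every admissible solution satisfies \eqref{A2} and \eqref{A3} with $K/2$ in place of $K$. At developed stations,
\begin{equation}\label{smallN}
 \cN\le C_K\Lambda_0^{1/6}+o(1),
\end{equation}
where $\Lambda_0=0$ if $u_0=2y$, and $\Lambda_0=e^{-\e x_0/8}$ otherwise.
\end{proposition}

\begin{proof}
\emph{Step 1: the slope.} Take a cutoff supported in $|t|<1/3$, with $\chi=1$ on $I_{1/4}$. By \eqref{d0}, $d_0\lesssim1$ in local variables whenever the inlet terms are present. Lemmas~\ref{vort} and~\ref{inlet} and \eqref{smallslope} then give $R_{\inl}\lesssim d_0K+o(1)$. By \eqref{S4} and \eqref{Q}, the other error terms in \eqref{EN} are bounded by
\[
 \int_{I_{1/3}}\Bigl(mE^{\frac13}D^{\frac53}+(1+m)E^2D+E^{\frac95}D^{\frac65}+ED+\eta D^2\Bigr)dt.
\]
Apply H\"older's inequality with $m\in L^{18}$, $E\in L^{9/2}$ and $D\in L^2$. For the first three terms, the reciprocal exponents add up to $26/27$, $1$ and $1$. Lemma~\ref{strong} gives
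\begin{equation}\label{imp}
 \|\sqrt\rho\,u\dv\sigma\|_{\inl}^2+\iint\rho u|\nabla^2\sigma|^2\lesssim\Lambda^{1/3}K^{5/3}+d_0K+o(1).
\end{equation}
By \eqref{S2},
\[
 \|\nabla\bv\|+\|\rho\nabla^2\bv\|\lesssim E+\|\sqrt{\rho u}\,\nabla^2\sigma\|+mE^{1/3}D^{2/3}.
\]
So the integral over $I_{1/3}$ of the square of the left side obeys the bound \eqref{imp} as well. At a developed station $\sw\sim1$, and the term $d_0K$ is absent or zero. This remains true at the stations needed to cover $I_{1/2}$, and \eqref{smallN} follows.

\emph{Step 2: the weight in the core.} The vorticity equation can also be written
\[
 u\varpi_t-\Delta\varpi=\frac{v^r}r\varpi-\bv\cdot\nabla'\varpi=O(|\bv||\nabla'\varpi|).
\]
Multiply it by $\xi^2\varpi_t$, where $\xi=\rho y$. We have $|\nabla\xi|\lesssim1$ and $|\xi_t|\lesssim y$. Since $\p_x\varpi=0$ at the outlet, the only end term of unfavorable sign is $\frac12\|\xi\nabla'\varpi_0\|^2\lesssim1$. Using $|\bv|\lesssim\sqrt y\|\nabla\sigma\|$, we obtain
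\[
 \iint u\xi^2|\Delta\bv|^2\lesssim1+\int_{I_{1/3}}\bigl(mE^{\frac13}D^{\frac53}+mD+m^2+\eta^2D^2\bigr)dt\lesssim K^{5/3}+o(1).
\]
Two integrations by parts give $\|\xi\nabla^2\bv\|_2\lesssim\|\xi\Delta\bv\|_2+\||\nabla\xi|\nabla\bv\|_2$. There are no end terms, because $\p_x\bv$ vanishes at one end and $\bv$ at the other. With Step~1 and \eqref{far}, we conclude that
\[
 \cI+\|D\|_{L^2(I_{1/4})}\lesssim K^{5/6}+o(1).
\]

\emph{Step 3: the vorticity.} On each section, $|u-U|\le2\theta$ and $\nabla'^2(u-U)$ is bounded in $L^2$. Also $\nabla\bu'$ is $o(1)$ in $L^2$ and bounded in $H^1$, by Lemma~\ref{vort}. One-dimensional interpolation shows that $\omega-\Omega=o(1)$ uniformly where $a\ge1/2$.

Return to the original variables. We have shown that $h|\omega-\Omega|=o(1)$ for $y\le1/2$, and so $h|\omega|\lesssim1+o(1)$ there. On $y=1/2$, \eqref{P1} and \eqref{C1} give
\[
 |\omega|\le\min\{C_Kh^{49},\ C+o(1)/h\}\le C+o(1).
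\]
At the inlet, $|\omega_0|\lesssim1$ for $y\ge1/2$. The maximum principle gives $|\omega|\lesssim1+o(1)$ throughout $\{y\ge1/2\}$.

The implicit constants depend only on $M$, so a large $K$ proves the proposition.
\end{proof}

From now on $K$ has this value.

\subsection{Relaxation to Poiseuille flow}

\begin{proposition}\label{decay}
For $\theta$ and $\e/\delta$ small, every admissible solution satisfies \eqref{M2} on $1/\e\le x\le L$. If $u_0=2y$ and $\delta=1$, then $\bu_P$ is the only admissible solution, and the linearization of \eqref{trunc} at $\bu_P$ has trivial kernel.
\end{proposition}

\begin{proof}
On the developed part of the pipe we use $h=1$ and $t=\e x$, which changes all norms by bounded factors. The computation in Lemma~\ref{energy} applies there to any smooth weight $\rho(t)\ge0$. Since $u_P=2-r^2/2$,
\[
 \int\mathcal Q[u_P]\,dy=2\|\nabla\sigma\|^2+\|\nabla'\sigma\|^2.
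\]
With Lemma~\ref{linear}, this shows that $\int(u|\nabla^2\sigma|^2+\mathcal Q[u_P])\,dy\ge D^2/C_K$. By the same lemma, \eqref{S4} and \eqref{Q}, the term $\mathcal Q[\tilde u]$ and the cubic term contribute at most $C_K\cN^3$ on each interval $I_{1/4}$.

Given $\kappa>0$, \eqref{smallN} provides $T\ge2$ such that $\cN\le\kappa$ for $\e x_0\ge T$, once $\theta$ and $\e/\delta$ are small. For $1\le\e x\le T+2$, \eqref{M2} follows from \eqref{A1}. Beyond this range, take $\rho=e^{2ct}\chi_T(t)$, where $0<c\le1$ and $\chi_T$ increases from $0$ to $1$ on $[T,T+1]$. Summing over a covering with bounded overlap, we get from \eqref{EN}
\[
 \int\rho D^2dt\le C_K(\kappa+c)\int\rho D^2dt+C_Ke^{2cT}.
\]
For small $\kappa$ and $c$, the integral is bounded independently of $L$. Lemma~\ref{linear} gives $\|\tilde\bu\|_{H^2(B)}\le Ce^{-ct}$, and this norm controls $\sup|\tilde\bu|/y$.

If $u_0=2y$, then $\cN=o(1)$ at every station and $d_0=0$. Take $\rho=1$. By Lemmas~\ref{inlet} and~\ref{linear}, $R_{\inl}=o(1)\cN^2$. Thus
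\[
 \cI^2+\int D^2dt\le o(1)\Bigl(\cI^2+\int D^2dt\Bigr).
\]
So $\bu'=0$ and $\bu=\bu_P$.

For a solution of the linearized problem, $\sigma=\bv/u_P$ satisfies \eqref{slope} with $u=u_P$ and $\bn=0$. At the inlet, $\varpi=\p_x\sigma=0$. With $\rho=1$, the computation of Lemma~\ref{energy} has no error terms and gives $\sigma=0$. Hence $\gamma_x=0$, and so $\gamma=0$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

Fix $\theta$ so small that Propositions~\ref{close} and~\ref{decay} apply. It remains to improve \eqref{A1}.

\begin{proposition}\label{conv}
Let $\mu(\nu)$ be the supremum of $|\bu-U\be|/U$ over all admissible solutions with data in $\mathcal A(\delta,M)$ and $\e/\delta\le\nu$. Then $\mu(\nu)\to0$ as $\nu\to0$.
\end{proposition}

\begin{proof}
Take admissible solutions with $\e_n/\delta_n\to0$ and stations $x_n$. We show that the relative error on the section $x=x_n$ tends to zero along a subsequence. If $\e_nx_n\to\infty$, this follows from Propositions~\ref{profile} and~\ref{decay}.

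Suppose that $\e_nx_n$ is bounded, and let $h_n=h(\e_nx_n)$. If $h_n$ stays away from zero, use the variables $(\e_nx,y)$. If $h_n\to0$, use $(\e_nx/h_n^2,y/h_n)$. In the chosen variables, we may assume that the inlet thickness tends to $\bar\delta$ and the station tends to $T$. Then $\bar\delta^2+T>0$. By Lemma~\ref{compact}, $U_n$ converges to a concave regular solution $\bar U$, in the pipe or on the half-line.

On compact subsets of $\{0\le t\le T:\bar\delta^2+t>0\}$, \eqref{kin} and \eqref{A3} bound $\p_t\bu_n$ in $L^2$. Lemma~\ref{vort} bounds $\nabla\bu_n$ in $L^\infty_tH^1$ and shows that $\nabla\bu_n'\to0$ in $L^\infty_tL^2$. On the half-line, \eqref{C1} controls the tails. Along a subsequence,
\[
 \frac{\bu_n-\bar u\,\be}{\min\{y,1\}}\longrightarrow0\qquad\text{uniformly}
\]
on these time intervals, for some function $\bar u$.

Write $\dv\sigma_n=\p_ys_n$ as before. These functions converge weakly in $L^2$ to some $-\bar k=\p_y\bar s$, and incompressibility gives $\bar u_t+(\bar u\bar s)_y=0$. Test \eqref{slope} with a radial field $\zeta$ such that $\dv\zeta=\varphi_y$, where $\varphi(t,y)$ is smooth and compactly supported. Since $\p_x\zeta=O(\eta)$, the limit is
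\[
 \iint(\bar u^2\bar k+\bar F)\varphi_y=0.
\]
So $\bar u^2\bar k+\bar F$ is a function $\bar G(t)$, which vanishes on the half-line because it lies in $L^2_y$. By \eqref{A1} and \eqref{C1}, $\bar u$ is a regular solution of thickness $\bar\delta$. It has the same initial value as $\bar U$. Lemma~\ref{uniq} gives $\bar u=\bar U$ at $t=T$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $0<s\le1$, put
\[
 u_0^s(y)=u_0(sy)\Big/\int_0^1u_0(sy')\,dy',\qquad\delta_s=\min\{1,\delta/s\},
\]
and let $u_0^0=2y$ and $\delta_0=1$. This path is continuous in $C^\infty([0,1])$. The denominator is comparable to $\min\{1,s/\delta\}$, so $u_0^s\in\mathcal A(\delta_s,M')$ with $M'$ depending only on $M$. Choose $K$ and $\theta$ for $M'$. Then choose $\nu_0$ so that Propositions~\ref{close} and~\ref{decay} apply and $\mu(\nu_0)\le\theta/2$. Note that $\e/\delta_s\le\nu_0$ for all $s$.

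Fix $L\ge2/\e$. Let $\mathcal X$ be the space of functions $\gamma\in C^{3,1/2}((\mathbb R/4L\mathbb Z)\times\overline{B_4})$ that are radial, odd about $x=0$, even about $x=L$, and satisfy $\gamma=\gamma_r=0$ on the wall. Given $s$ and $\gamma$, form $\bu$ and $\omega$, and let $\mathcal T_s\gamma\in\mathcal X$ solve
\[
 \e\Delta_5^2(\mathcal T_s\gamma)=\bu\cdot\nabla\omega-\e\Delta_5\omega_0.
\]
The right side is extended from $(0,L)$ with the same parities. By $W^{4,p}$ estimates \cite{ADN}, $\mathcal T$ is continuous and compact on $[0,1]\times\mathcal X$, and it is quadratic in $\gamma$. Its fixed points are the solutions of \eqref{trunc}.

Let $\mathcal O$ be the set of pairs $(s,\gamma)$ for which $\sup|\bu-U\be|/U<\theta$ and the suprema in \eqref{A2} and \eqref{A3} are less than $K$. The first quantity is continuous in $(s,\gamma)$, by the remarks after Lemma~\ref{compact}. The others are continuous wherever the first is at most $1/2$. Indeed, Taylor's formula bounds $\bu/y$ in $C^1$, and $\sqrt y\,\nabla^2(\bu/y)$ in $L^\infty$, by $\|\bu\|_{C^{2,1/2}}$. So $\mathcal O$ is open.

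Fixed points in $\overline{\mathcal O}$ are admissible. By Propositions~\ref{close} and~\ref{conv}, they lie in $\mathcal O$. They also form a bounded set. To see this, note that $\bu$ and $\gamma$ are uniformly bounded, and interpolate in $\|\gamma\|_{W^{4,p}}\le C_{\e,L}(1+\|\gamma\|_{W^{3,p}})$. We intersect $\mathcal O$ with a large ball. The Leray--Schauder degree of $I-\mathcal T_s$ on its sections is then independent of $s$. At $s=0$ it equals $\pm1$, because Proposition~\ref{decay} shows that $\gamma=0$ is the only fixed point and is nondegenerate. Hence there is an admissible solution for $s=1$.

This solution satisfies \eqref{M1} and \eqref{M2} for $x\le L$. For fixed $\e$, local $W^{4,p}$ bounds are independent of $L$. Along a sequence $L\to\infty$, the velocities therefore converge in $C^2_{\rm loc}(\overline{\mathcal C})$. The limit satisfies the vorticity equation, the boundary conditions, \eqref{M1} and \eqref{M2}. The pressure exists because $\mathcal C$ is simply connected.
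\end{proof}

\begin{proof}[Proof of Corollary~\ref{laws}]
By \eqref{M1}, in the first two parts we may replace $u$ by $U(t,y)$ with $t=\e x$.

For the first part, pass to a subsequence on which $t$ has a limit in $[0,\infty]$. If the limit is finite and positive, then $U/U^*\to1$ by Lemma~\ref{compact}(1). If it is infinite, both profiles are asymptotic to $2y$. If it is zero, apply Lemma~\ref{compact}(2) with $h_n=\sqrt{t_n}$ to $U$, and also to $U^*$, which obeys the same bounds. Both limits have thickness zero, so both equal the Blasius solution by Lemma~\ref{uniq}.

For the second part, $U^*(t,1)$ tends to $1$ as $t\to0$ and to $2$ as $t\to\infty$. By the axis inequality of Proposition~\ref{profile}, it is nondecreasing, and strictly increasing while it is less than $2$. This defines $t_q$. The nondecreasing functions $U(t,1)$ converge to $U^*(t,1)$ for each $t>0$, and the claim follows.

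For the third part, the mean of the axial momentum equation is $\frac d{dx}(\|u\|^2+\bar p)=-\e u_y(x,0)$. Since $\|2y\|^2=4/3$, \eqref{M2} gives
\[
 \lim_{x\to\infty}\bigl(\bar p(0)-\bar p(x)-2\e x\bigr)=\frac43-\|u_0\|^2+\int_0^\infty\bigl(u_y(t/\e,0)-2\bigr)\,dt.
\]
Here $\|u_0\|\to1$. By \eqref{M1}, \eqref{P1} and \eqref{M2}, the integrand is bounded by $C(1+t^{-1/2})e^{-ct}$. By the first part, it converges pointwise to $U^*_y(t,0)-2$. Dominated convergence completes the proof.
\end{proof}

\end{document}
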